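\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bT{\mathbb{T}}
\def\bE{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\sm{\mathsf{m}}
\def\su{\mathsf{u}}
\def\sv{\mathsf{s}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Equilibrium states without small oscillation]{Unique Equilibrium States without Small Oscillation for Contact Partially Hyperbolic Diffeomorphisms}
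\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-$t$ maps of three-dimensional contact Anosov flows, such as geodesic flows of negatively curved surfaces, and the partially hyperbolic automorphisms of Heisenberg nilmanifolds. We prove that a H\"older potential either has an equilibrium state of zero entropy, or has a unique equilibrium state, which mixes exponentially. We then exclude the first alternative for every $C^{1+}$ potential when the time-$t$ map has no periodic points, and for every H\"older potential on the nilmanifold. The theorem of Sinai, Ruelle and Bowen, including analyticity of the pressure, therefore holds for these maps, although they have no hyperbolic measure. No restriction is placed on the size of the potential or on how much it varies along the center.
\end{abstract}

\maketitle

\section{Introduction}

A chaotic system has many invariant measures, and thermodynamic formalism selects among them by weighing entropy against the average of an observable. Let $f$ be a homeomorphism of a compact metric space, $\cM_f$ its set of invariant probability measures, and $\phi$ a continuous function, called the potential. The variational principle expresses the pressure as
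\[
P(f,\phi)=\sup\Big\{h_\mu(f)+\int\phi\,d\mu:\ \mu\in\cM_f\Big\}.
\]
A measure attaining the supremum is an \emph{equilibrium state}. For $\phi=0$ these are the measures of maximal entropy.

The model result is due to Sinai, Ruelle and Bowen \cite{Sin,Rue,Bow75}. For a mixing Anosov diffeomorphism, every H\"older potential has a unique equilibrium state, this measure mixes exponentially, and the pressure is real analytic. Much of this survives in low dimension. Li and Rivera-Letelier \cite{LR} treated the H\"older potentials of interval maps whose equilibrium states have positive entropy. Buzzi, Crovisier and Sarig \cite{BCS} proved, for $C^\infty$ surface diffeomorphisms, finiteness of the ergodic equilibrium states with entropy bounded away from zero.

Far less is known for partially hyperbolic diffeomorphisms. When the center is one-dimensional and the unstable entropy $h^u(f)$ exceeds the stable entropy $h^s(f)$, Mongez and Pacifico \cite{MP} obtained finitely many ergodic equilibrium states for H\"older potentials that oscillate by less than $h^u(f)-h^s(f)$. See \cite{MPP} for measures of maximal entropy with a two-dimensional center, and \cite{CFT} for Ma\~n\'e's examples. In these results a gap assumption forces the relevant measures to be hyperbolic. Without one, phase transitions are common \cite{LOR,ABR}.

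The oldest partially hyperbolic examples have no such gap. For the time-$t$ map of a geodesic flow, or an automorphism of a nilmanifold, $h^u(f)=h^s(f)$ and all center exponents vanish. Their measures of maximal entropy are understood, even after perturbation \cite{RHTU,CP}. Climenhaga, Pesin and Zelerowicz \cite{CPZ} and Carrasco and Rodriguez-Hertz \cite{CRH1,CRH2} proved uniqueness of the equilibrium state for special potentials, such as those constant on center leaves or of the form $\int_0^t\phi\circ X_s\,ds$ for the flow $X_s$. The exponential mixing theorems for flows \cite{Dol,Liv,TZ} concern the equilibrium states of this last class. For a general potential, Birkhoff sums at two points of a center leaf drift apart linearly, and these methods do not apply. An example in \cite{CRH1} shows that the leafwise measures on which they rest may fail to exist. As far as we know, no uniqueness theorem for these maps covers general potentials of large oscillation.

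Here we remove the restrictions on the potential for the following class.

\begin{defi}\label{d.contact}
Let $M$ be a closed connected $3$-manifold with a smooth contact form $\lambda$ and Reeb flow $X_t$. A smooth diffeomorphism $f$ is a \emph{contact partially hyperbolic diffeomorphism} if either
\begin{enumerate}
\item[(I)] the flow is Anosov and $f=X_t$ for some $t\ne0$, or
\item[(II)] the flow is a free circle action with orbit space $\bT^2$, and $f$ preserves $\lambda$ and induces an Anosov diffeomorphism of $\bT^2$.
\end{enumerate}
\end{defi}

In both cases the center bundle is the Reeb direction and $E^s\oplus E^u=\ker\lambda$. Geodesic flows of closed negatively curved surfaces give type (I). A partially hyperbolic automorphism of a three-dimensional Heisenberg nilmanifold, or its square, is of type (II). We call $\mu\in\cM_f$ \emph{exponentially mixing} if, for H\"older $g_1,g_2$, the correlation $\int g_1\cdot g_2\circ f^n\,d\mu$ converges exponentially fast to $\int g_1\,d\mu\int g_2\,d\mu$.

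\begin{mainthm}
Let $0<\alpha<1$ and suppose that either
\begin{enumerate}
\item[(a)] $f$ is the time-$t$ map of a contact Anosov flow on a closed connected $3$-manifold, $f$ has no periodic points, and $\mathcal B=C^{1+\alpha}(M)$; or
\item[(b)] $f$ is a partially hyperbolic automorphism of a three-dimensional Heisenberg nilmanifold, and $\mathcal B=C^{\alpha}(M)$.
\end{enumerate}
Then every $\phi\in\mathcal B$ has a unique equilibrium state. It has full support and positive entropy, and it is exponentially mixing. The pressure is real analytic on $\mathcal B$.
\end{mainthm}

For a given flow, (a) holds for all but countably many $t$. On a hyperbolic surface with algebraic traces, for instance an arithmetic one, it holds for $t=1$, since the lengths of closed geodesics are irrational by Lindemann's theorem. The Main Theorem combines the next three results.

\subsection{Potentials that are not frozen}
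Call $\phi$ \emph{frozen} if it has an equilibrium state of zero entropy. Equivalently, $P(f,\phi)=\max_\mu\int\phi\,d\mu$. The potentials that are not frozen form a $C^0$-open set.

\begin{maintheorem}\label{A}
Let $f$ be a contact partially hyperbolic diffeomorphism and let $\phi\in C^\alpha(M)$ be a potential that is not frozen. Then $\phi$ has a unique equilibrium state, which has full support and is exponentially mixing. The pressure is real analytic near $\phi$ in $C^\alpha(M)$.
\end{maintheorem}

For example, Theorem \ref{A} applies whenever $\sup\phi-\inf\phi<h_{\rm top}(f)$. For these maps the bound $h^u(f)-h^s(f)=0$ of \cite{MP} can thus be replaced by the whole topological entropy.

\subsection{Potentials that are differentiable along the center}

\begin{maintheorem}\label{B}
Let $f$ be a contact partially hyperbolic diffeomorphism. Suppose that $\phi$ and its derivative along the Reeb flow are H\"older. Then every ergodic equilibrium state of $\phi$ with zero entropy is carried by a periodic orbit of $f$.
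\end{maintheorem}

\subsection{Automorphisms of nilmanifolds}

\begin{maintheorem}\label{C}
A partially hyperbolic automorphism of a three-dimensional Heisenberg nilmanifold has no frozen H\"older potential.
\end{maintheorem}

To our knowledge, these are the first accessible partially hyperbolic diffeomorphisms with neutral center for which the conclusions of Sinai, Ruelle and Bowen are known for all H\"older potentials.

\begin{remark}
Our results are confined to the contact class in dimension three, which is not open. We do not decide whether a map of type (I) can have a frozen potential that is merely H\"older, or a smooth potential frozen on a periodic orbit.
\end{remark}

\subsection{Sketch of the proof of the Main Theorem}
\begin{itemize}
\item[(1)] We code $f$ by a circle extension of a subshift. The contact structure identifies the interaction of past and future in the circle coordinate with an area.
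\item[(2)] If the potential is not frozen, each long word has exponentially small weight, while the total weight is subexponential. The words that carry the weight must then branch at most scales. This gives a fractal uncertainty principle that needs no Gibbs property.
\item[(3)] The potential couples the Fourier modes of the circle, so they cannot be treated one at a time. We cut an orbit of length $C\log R$ into boundedly many pieces and record the circle coordinate at the cuts with precision $R^{-\epsilon}$. The weight then factorizes, and (2) damps frequencies of size $R$ by a power of $R$.
\item[(4)] Letting each dyadic range of frequencies evolve for its own time produces a parametrix for the transfer operator. This proves Theorem \ref{A}.
\item[(5)] Partition functions grow at most polynomially once the pressure is subtracted. From an equilibrium state of zero entropy we build too many orbits. For Theorem \ref{B} we permute loops, and for Theorem \ref{C} we insert homoclinic excursions whose center displacements cancel.
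\end{itemize}
The cancellation in (2) follows Dolgopyat's method \cite{Dol} in the form given by Dyatlov and Jin \cite{DJ}, and we use Bourgain's regularization of trees \cite{Bou}. The principle that non-concentration at most scales is enough appears in the work of Khalil \cite{Kha}.

\subsection*{Organization of the paper}
Section \ref{s.prelim} sets up the symbolic model. Sections \ref{s.fup} and \ref{s.transfer} carry out steps (2) to (4) in that model. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{s.A}, \ref{s.B} and \ref{s.C}.

\section{Preliminaries}\label{s.prelim}

We write $\bT=\bR/\bZ$, $e(t)=e^{2\pi it}$ and $\nu(g)=\int g\,d\nu$. A subscript $n$ on a potential or roof function denotes a Birkhoff sum. The letter $C$ denotes constants that may change from line to line. After rescaling $\lambda$, we assume $f=X_1$ in case (I) and that the circle action has period one in case (II).

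\subsection{The symbolic model}
Let $\hat\Sigma$ be a two-sided subshift of finite type, $\Sigma$ its one-sided version and $\sigma$ the shift. Two sequences are at distance $\theta^n$ if they first differ in position $\pm n$, where $0<\theta<1$. All words are admissible, and $[v]\subset\Sigma$ is the cylinder of the word $v$. For a symbol $a$, let $\Sigma_a^-$ be the set of left-infinite sequences that can precede $a$, and fix $y^a\in[a]$. Given a Lipschitz function $\tau$ on $\Sigma$, put, for $\xi,\xi'\in\Sigma_a^-$ and $y,y'\in[a]$,
\begin{align*}
\Delta(\xi,y)&=\sum_{k\ge1}\big(\tau(\xi_{-k}\cdots\xi_{-1}y)-\tau(\xi_{-k}\cdots\xi_{-1}y^a)\big),\\
D(\xi,\xi';y,y')&=\Delta(\xi,y)-\Delta(\xi,y')-\Delta(\xi',y)+\Delta(\xi',y').
\end{align*}
Changing $\xi$ or $y$ beyond the $n$ symbols nearest the origin changes $\Delta$ by $O(\theta^n)$. On $\hat\Sigma\times\bR$ consider the commuting maps
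\[
S(x,s)=(\sigma x,s-\tau(x)),\qquad F(x,s)=(x,s+1).
\]

\begin{prop}\label{p.model}
There are a mixing subshift, a number $\theta$, a Lipschitz function $\tau>0$ on $\Sigma$ and a Lipschitz map $\pi:\hat\Sigma\to M$ such that, with $\pi(x,s)=X_s\pi(x)$, the following hold.
\begin{enumerate}
\item[(a)] In case (I), $\pi\circ S=\pi$ and $\pi\circ F=f\circ\pi$, and $\pi$ induces a finite-to-one map from $(\hat\Sigma\times\bR)/S$ onto $M$. In case (II) the same holds with $S$ and $F$ exchanged.
\item[(b)] For each $a$ there are surjections $\sv:\Sigma_a^-\to[0,1]$ and $\su:[a]\to[0,1]$ that send the cylinder of a word $p$ to an interval $I_p$. On either side, disjoint cylinders give intervals with disjoint interiors. If $p'$ extends $p$ by $k$ symbols, then $C^{-1}e^{-Ck}\le|I_{p'}|/|I_p|\le Ce^{-k/C}$.
\item[(c)] There is $C_1\ge1$ such that $|D(\xi,\xi';y,y')|$ lies between $C_1^{-1}$ and $C_1$ times $|\sv(\xi)-\sv(\xi')|\,|\su(y)-\su(y')|$.
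\end{enumerate}
\end{prop}

\begin{proof}
In case (I) take a Markov family of small rectangles \cite{Rat,Bow73}, each of which is a product of two arcs and consists of strong stable arcs issuing from a strong unstable arc (see also \cite[Section 3.1]{TZ}). Let $\tau$ be the return time. Passing to the first return to a subfamily makes the subshift mixing. In case (II), lift a Markov partition of $\bT^2$ by small rectangles to rectangles of the same kind. Define $\tau$ by $f\pi(x)=X_{-\tau(x)}\pi(\sigma x)$, with a positive determination that is continuous on each rectangle of the second generation. In both cases $\tau$ depends only on the future, and (a) holds for $\theta$ close to $1$.

The weak foliations are $C^{1+}$ \cite{HK}. The positions $\sv$ and $\su$ of the weak unstable and weak stable leaves are therefore $C^{1+}$ coordinates on the local orbit space of the Reeb flow, and (b) is the usual bounded distortion estimate.

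For fixed $y$ and $s$, the points $\pi(\xi y,s)$ lie on one strong stable arc. For fixed $\xi$, the points $\pi(\xi y,-\Delta(\xi,y))$ are backward asymptotic and lie on one strong unstable arc. Thus a path of four strong arcs around the rectangle determined by $\xi,\xi',y,y'$ ends at Reeb time $\pm D$ from its start. Since $\lambda$ vanishes on strong arcs, Stokes' theorem shows that $|D|$ is the $d\lambda$-area of this rectangle. The form $d\lambda$ has a continuous nonvanishing density in the coordinates $(\sv,\su)$, which gives (c).
\end{proof}

\subsection{Reduction to a circle extension}
Let $\Omega=\Sigma\times\bT$, with the maximum metric, and
\[
T(x,t)=(\sigma x,t-\tau(x)).
\]
We identify $T$-invariant measures with their natural extensions to $\hat\Sigma\times\bT$. If $\nu\in\cM_T$ projects to $\bar\nu$ on $\Sigma$, then $h_\nu(T)=h_{\bar\nu}(\sigma)$, because the extension is isometric. Put $\varrho=\tau$ in case (I) and $\varrho=1$ in case (II).

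\begin{lemma}\label{l.reduction}
There are a surjection $\nu\mapsto\mu$ from $\cM_T$ to $\cM_f$ and a bounded linear map $\phi\mapsto\phi^\sharp$ from $C^\alpha(M)$ to $C^{\alpha/3}(\Omega)$ such that
\[
h_\mu(f)=h_\nu(T)/\nu(\varrho),\qquad \mu(\phi)=\nu(\phi^\sharp)/\nu(\varrho).
\]
If the derivative of $\phi$ along the flow is also $\alpha$-H\"older, the functions $\phi^\sharp(x,\cdot)$ are bounded in $C^{1+\alpha/3}(\bT)$.
\end{lemma}

\begin{proof}
Finite-to-one factor maps preserve the entropy of each measure, and invariant measures lift. In case (II) take $\mu=\pi_*\nu$ and $\phi^\flat=\phi\circ\pi$.

In case (I), choose a smooth nondecreasing $\rho:\bR\to[0,1]$ with $\rho'$ compactly supported and $\sum_j\rho'(s+j)=1$. The function $\chi(x,s)=\rho(s)-\rho(s-\tau(x))$ satisfies $\sum_k\chi\circ S^k=1$ and $\sum_j\chi\circ F^j=\tau$. Lift $\nu$ to a measure $\tilde\nu$ on $\hat\Sigma\times\bR$, invariant under $S$ and $F$, and put
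\[
\mu=\pi_*(\chi\tilde\nu)/\nu(\tau),\qquad \phi^\flat=\sum_j(\chi\cdot\phi\circ\pi)\circ F^j.
\]
Then $\mu(\phi)=\nu(\phi^\flat)/\nu(\tau)$. Every $F$-invariant probability on the quotient by $S$ comes from some $\tilde\nu$. Averaging it over the translations by $s\in[0,1]$ does not change its entropy and gives the flow-invariant measure over $\bar\nu$. So the entropy formula is Abramov's.

It remains to apply Sinai's lemma. Let $\iota$ replace the past of a point of $\hat\Sigma\times\bT$ by a reference past depending only on $x_0$. Put
\[
U=\sum_{n\ge0}(\phi^\flat\circ T^n-\phi^\flat\circ T^n\circ\iota),\qquad \phi^\sharp=\phi^\flat+U\circ T-U.
\]
Then $\phi^\sharp$ does not depend on the past. The $n$-th term of $U$ is $O(\theta^{\alpha n})$ in $C^0$ and $O(\theta^{-\alpha n})$ in $C^\alpha$. Under the last hypothesis it is also bounded in $C^{1+\alpha}$ on each circle. Interpolation gives the stated regularity.
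\end{proof}

It follows that
\begin{equation}\label{e.Phi}
\Phi=\phi^\sharp-P(f,\phi)\varrho
\end{equation}
has pressure $P(\Phi)=0$ for $T$. Moreover, $\mu$ is an equilibrium state of $\phi$ exactly when $\nu$ is one of $\Phi$, and $\phi$ is frozen exactly when $\Phi$ is. When working on $\Omega$ we rename the exponent so that $\Phi\in C^\alpha(\Omega)$.

\subsection{Transfer operators and weights}
For a word $v$ of length $n$ that can precede $x$, let $T_v^{-1}(x,t)=(vx,t+\tau_n(vx))$. These branches are uniformly Lipschitz. Hence, for complex $\Psi\in C^\alpha(\Omega)$ and $d(z,z')<1$,
\begin{equation}\label{e.dist}
|\Psi_n(T_v^{-1}z)-\Psi_n(T_v^{-1}z')|\le Cn\|\Psi\|_\alpha\, d(z,z')^\alpha .
\end{equation}
The transfer operator is $\cL_\Psi g(z)=\sum_{Tz'=z}e^{\Psi(z')}g(z')$.

For a real $\Phi$ with $P(\Phi)=0$, define the \emph{weight} of a word and the total weight by
\[
Z(v)=\max_{[v]\times\bT}e^{\Phi_{|v|}},\qquad \Gamma_n=\sum_{|v|\le n}Z(v),
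\]
where the empty word has weight $1$. For a set $E$ of words, $Z(E)$ is the sum of their weights. The points realizing the weights of the words of length $n$ are $(n,\frac12)$-separated, so
\begin{equation}\label{e.Z}
Z(vw)\le Z(v)Z(w),\qquad \Gamma_n=e^{o(n)}.
\end{equation}

The next lemma is an elementary case of the fact that neutral directions carry no entropy \cite{LY}.

\begin{lemma}\label{l.jensen}
Let $\Psi$ be real, $\nu\in\cM_T$, and $g>0$ continuous. Then
\[
h_\nu(T)+\nu(\Psi)\le\int\log\frac{\cL_\Psi g}{g}\,d\nu.
\]
If $\cL_\Psi g=g$, equality holds exactly when $\nu$ is stationary for the Markov operator $h\mapsto\cL_\Psi(gh)/g$.
\end{lemma}

\begin{proof}
Let $p(x)$ be the conditional $\bar\nu$-probability of $x_0$ given $\sigma x$, and let $\cL_ph(z)=\sum_{Tz'=z}p(z')h(z')$. Average $\nu$ over the rotations by angles in $[-\delta,\delta]$. The result $\nu_\delta$ is invariant and has a bounded density with respect to the invariant measure $\bar\nu\times{\rm Leb}$. This density is an invariant function, so $\nu_\delta(\cL_ph)=\nu_\delta(h)$. For continuous $h$, the function $\cL_ph$ is equicontinuous in $t$, and letting $\delta\to0$ gives $\nu(\cL_ph)=\nu(h)$. Thus $p$ is also the conditional $\nu$-probability of a point given its image. Since $h_\nu(T)=-\bar\nu(\log p)$,
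\[
h_\nu(T)+\nu(\Psi)=\int\sum_{Tz'=z}p(z')\log\frac{e^{\Psi(z')}g(z')}{p(z')g(z)}\,d\nu(z).
\]
Both assertions follow from Jensen's inequality and its equality case.
\end{proof}

For $\zeta>P(\Psi)$, the function $g=\sum_{n\ge0}e^{-\zeta n}\cL_\Psi^n1$ satisfies $\cL_\Psi g=e^\zeta(g-1)$. The lemma then gives
\begin{equation}\label{e.blowup}
\Big\|\sum_{n\ge0}e^{-\zeta n}\cL_\Psi^n1\Big\|_\infty\ge\big(1-e^{P(\Psi)-\zeta}\big)^{-1}.
\end{equation}

\begin{lemma}\label{l.minimal}
\begin{enumerate}
\item[(a)] If $G\not\equiv0$ is continuous on $\Sigma$ and $G\circ\sigma=e(b\tau+c)G$ with $b,c\in\bR$, then $b=0$, $c\in\bZ$ and $G$ is constant.
\item[(b)] A nonempty closed set $Y\subset\Omega$ with $T^{-1}Y\subset Y$ equals $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The modulus of $G$ is invariant, hence constant. Iterating the equation along a past $\xi$ gives $G(y)/G(y')=e(b\Delta(\xi,y)-b\Delta(\xi,y'))$. So $bD$ takes only integer values. By Proposition \ref{p.model}, $D$ takes arbitrarily small nonzero values, so $b=0$. The rest follows because $\sigma$ is mixing.

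(b) We may take $Y$ minimal. It projects onto $\Sigma$, and each rotation of $Y$ is equal to $Y$ or disjoint from it. So the fibers of $Y$ are cosets of one closed subgroup of $\bT$. Suppose that this subgroup has finite order $b$. Then $G(x)=e(bt)$, for $(x,t)\in Y$, is well defined and continuous, and $G\circ\sigma=e(-b\tau)G$. This contradicts (a).
\end{proof}

\section{Consequences of $P(\Phi)>\max_\nu\int\Phi\,d\nu$}\label{s.fup}

In this section and the next, $\Phi\in C^\alpha(\Omega)$ is real, is not frozen, and has $P(\Phi)=0$. Since $\frac1n\max\Phi_n\to\max_\nu\nu(\Phi)<0$, there is $\gamma_0>0$ with
\begin{equation}\label{e.small}
e^{-C|v|}\le Z(v)\le Ce^{-\gamma_0|v|}.
\end{equation}
For each word $v$ fix a left-infinite extension $v^-$ and a right-infinite extension $v^+$.

\begin{prop}\label{p.fup}
There are $c,C_0>0$ with the following property. Let $a$ be a symbol, $|b|\ge2$ and $n\ge C_0\log|b|$. Let $A,B$ be complex functions on the words of length $n$, with $|A|,|B|\le Z$. Then
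\[
\Big|\sum_{v,w}A(v)B(w)\,e\big(b\Delta(v^-,w^+)\big)\Big|\le C\,\Gamma_n^4\,|b|^{-c},
\]
where $v$ runs over the words that can precede $a$, and $w$ over those that begin with $a$.
\end{prop}

\subsection{Branching at most scales}
The words that can precede $a$, extended leftward from the empty word, form the \emph{past tree}. The words extended rightward from $a$ form the \emph{future tree}. Let $L$ be large. In either tree, a \emph{node of level $k$} is a word $p$ with $|I_p|\le e^{-kL}$ that extends no shorter word with this property.

By Proposition \ref{p.model}(b), the intervals of level $k$ have disjoint interiors and lengths in $[C^{-1}e^{-kL},e^{-kL}]$. Each node of level $k+1$ is obtained from a node of level $k$, its parent, by adding a word $v$ with $L/C\le|v|\le CL$. Here $C$ does not depend on $L$. By \eqref{e.Z} and \eqref{e.small}, there is $\eta>0$ such that, for all large $L$, the added words satisfy
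\begin{equation}\label{e.incr}
3Z(v)\le e^{-20\eta L},\qquad\sum_vZ(v)\le e^{\eta L},
\end{equation}
and the root has weight at most $e^{\eta L}$.

Let $K$ be the least integer with $C_1|b|e^{-KL}\le\frac14$, and call the nodes of level $K$ \emph{leaves}. A nonempty set $U$ of leaves is \emph{uniform} if the weights in $U$ differ by a factor at most $2$ and, in the subtree of ancestors of $U$, all nodes of level $k$ have the same number $N_k$ of children. It is \emph{rich} if in addition $N_k\le3$ for at most $K/5$ values of $k$.

\begin{lemma}\label{l.rich}
If $L$ is large, the leaves of each tree can be partitioned into rich sets and a remainder of weight at most $e^{-\eta KL}$.
\end{lemma}

\begin{proof}
Let $E$ be a set of leaves with $Z(E)>e^{-\eta KL}$. It suffices to find a rich subset of $E$, for we can then remove it and repeat.

By \eqref{e.small}, some subset carrying a fraction $1/(CKL)$ of $Z(E)$ has weights within a factor $2$. For $k=K-1,\dots,0$ in turn, sort the surviving nodes of level $k$ by the dyadic range of their number of surviving children. There are at most $CL$ classes, and we keep the one with the most leaves. Then delete at most half of the children of each kept node, so that these numbers become equal. All surviving nodes of level $k+1$ carry equally many leaves, so this step keeps at least a fraction $1/(2CL)$ of the leaves. We end with a uniform set $U$ satisfying
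\[
Z(U)\ge(CL)^{-2K}Z(E)\ge e^{-2\eta KL},
\]
provided that $L$ is large. Suppose that $N_k\le3$ for exactly $K'$ levels. Submultiplicativity and \eqref{e.incr} give $Z(U)\le e^{\eta L(K+1)-20\eta LK'}$. Hence $20K'\le3K+1\le4K$.
\end{proof}

We fix such an $L$, and then $C_0$ so large that the leaves have length at most $n$.

\subsection{Cancellation between rich sets}

\begin{lemma}\label{l.cancel}
Let $U$ and $U'$ be rich sets in the past and future trees. For each $p\in U$ choose $\xi_p\in\Sigma_a^-$ extending $p$, and for each $q\in U'$ choose $y_q\in[q]$. If $|a_p|,|a'_q|\le1$, then
\[
\Big|\sum_{p\in U,\ q\in U'}a_pa'_q\,e\big(b\Delta(\xi_p,y_q)\big)\Big|\le C|b|^{-c}\,\#U\,\#U' .
\]
\end{lemma}

\begin{proof}
We may assume $K\ge10$. Let $N_k$ and $N'_k$ be the branching numbers. At least $K/2$ values $k\in[1,K-1]$ satisfy both $N_k\ge4$ and $N'_{K-k}\ge4$. For an integer $Q$ to be fixed below, select among them $k_1<\dots<k_J$ with gaps at least $Q$ and $J\ge K/(2Q)$.

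\emph{Reduction to binary trees.} Choose a random subtree of the ancestors of $U$, starting from the root. At a node of level $k_i$, order the children along the line and keep those numbered $j$ and $j+2$ modulo $N_{k_i}$, with $j$ uniform. Another child lies between them. At every other node keep one uniformly chosen child. Each leaf is kept with probability $2^J/\#U$. Do the same independently for $U'$, branching at the levels $K-k_i$. By averaging, it is enough to bound the normalized sum over two such subtrees.

Index their points as $\xi_\omega$ and $y_{\omega'}$, with $\omega,\omega'\in\{0,1\}^J$. From now on $p$ and $q$ denote binary prefixes, and $\xi_p=\xi_{p0\cdots0}$. Put $r_i=e^{-(K-k_i)L}$ and $r_0=e^{-QL}r_1$, so that $r_{i-1}\le e^{-QL}r_i$. If $|q|=J-i$, the set $Y_q$ of future points with prefix $q$ has $\su$-diameter at most $r_i$. For $|p|=i$ define
\[
F_p(y)=2^{i-J}\sum_{\omega\text{ extends }p}a_\omega\,e\big(b\Delta(\xi_\omega,y)-b\Delta(\xi_p,y)\big).
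\]
For a small $\kappa>0$ to be fixed below, let $\|F\|_q$ be the larger of $\sup_{Y_q}|F|$ and $\kappa^{-1}r_i\operatorname{Lip}(F|_{Y_q})$. Lipschitz constants refer to the coordinate $\su$.

\emph{One step.} Let $|p|=i-1$ and $|q|=J-i$. Then
\[
F_p=\tfrac12(F_{p0}+EF_{p1}),\qquad E(y)=e\big(b\Delta(\xi_{p1},y)-b\Delta(\xi_{p0},y)\big).
\]
We have $E(y)/E(y')=e(bD)$ with $D=D(\xi_{p1},\xi_{p0};y,y')$. Proposition \ref{p.model}(c) and the choice of $K$ give
\[
|bD|\le|\su(y)-\su(y')|/(4r_i).
\]
If $y\in Y_{q0}$ and $y'\in Y_{q1}$, both pairs of points are separated by a whole child interval. As $C_1|b|e^{-KL}\ge e^{-L}/4$, we then have $\vartheta\le|bD|\le\frac14$, for a constant $\vartheta>0$ that does not depend on $Q$ or $b$.

Let $V^2=\frac12(\|F_{p0}\|_q^2+\|F_{p1}\|_q^2)$. On $Y_q$ we have $\operatorname{Lip}(F_p)\le3V/r_i$. Choose $Q$ with $3e^{-QL}\le\kappa^2$. Then the Lipschitz part of $\|F_p\|_{qj}$ is at most $\kappa V$, for $j=0,1$.

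Let $y_j$ maximize $|F_p|$ on $Y_{qj}$, and put $z_0=F_{p0}(y_0)$ and $z_1=E(y_0)F_{p1}(y_0)$. Then $F_p(y_0)=\frac12(z_0+z_1)$, and $F_p(y_1)$ is within $\kappa V$ of $\frac12(z_0+e(bD)z_1)$, where $\vartheta\le|bD|\le\frac14$. Since $|1+e(bD)|\le2\cos\pi\vartheta$, the mean square of these two main terms is at most $\frac12(1+\cos\pi\vartheta)V^2$. Therefore
\[
\tfrac12\big(\|F_p\|_{q0}^2+\|F_p\|_{q1}^2\big)\le\Big(\frac{1+\cos\pi\vartheta}2+3\kappa\Big)V^2\le(1-\kappa)V^2,
\]
if $\kappa$ is small in terms of $\vartheta$.

\emph{Iteration.} For $|p|=J$, the function $F_p$ is a constant of modulus at most $1$. Averaging the last inequality over $p$ and $q$, for $i=J,\dots,1$, yields
\[
2^{-J}\sum_{\omega'}|F_\emptyset(y_{\omega'})|^2\le(1-\kappa)^J.
\]
By Cauchy--Schwarz the normalized sum is at most $(1-\kappa)^{J/2}$. This proves the lemma, because $J\ge\log|b|/(2QL)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.fup}]
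The sum of $|A|$ over the words extending a leaf $p$ is at most $\Gamma_nZ(p)$, and likewise for $B$. So the remainders of Lemma \ref{l.rich} contribute at most $2\Gamma_n^3e^{-\eta KL}\le2\Gamma_n^3|b|^{-\eta}$.

On a rich set $U$, the vector $A$ lies in the product, over $p\in U$, of $\ell^1$ balls of radius $2\Gamma_nZ(U)/\#U$. The modulus of a bilinear form is maximized at extreme points, and these charge a single word for each leaf. By Lemma \ref{l.cancel}, a pair $(U,U')$ contributes at most $C\Gamma_n^2Z(U)Z(U')|b|^{-c}$. It remains to sum over the pairs, and to take $c\le\eta$.
\end{proof}

\section{Transfer operators for potentials that are not frozen}\label{s.transfer}

Let $\cU=\cU(\epsilon,H)$ be the set of complex $\Psi\in C^\alpha(\Omega)$ with $\|\Psi\|_\alpha<H$ and $\re\Psi<\Phi+\epsilon$. On $\cU$ we have $\|\cL_{\re\Psi}^n1\|_\infty\le e^{\epsilon n}\Gamma_n$. The number $\epsilon$ will be small and $H$ is arbitrary. The constants $C$ may depend on both.

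\subsection{High frequencies}
Choose $C_2$ so that, for all $R\ge4$, the integer $n=\lceil C_2\log R\rceil$ satisfies $n\ge C_0\log(2R)$ and $\theta^n\le R^{-2}$. Fix an integer $r\ge4/c$, and put $k=3r+1$.

\begin{prop}\label{p.high}
There is $c_1>0$ such that the following holds for small $\epsilon$ and all $\Psi\in\cU$. Let $R\ge4$, let $n$ be as above, and let $N=kn$. Suppose that $g(x,t)$ depends on $x$ only through its first $n$ symbols, and is a trigonometric polynomial in $t$ with frequencies $R/2\le|b|\le2R$. Then
\[
\|\cL_\Psi^Ng\|_\infty\le CR^{-c_1}\|g\|_\infty .
\]
\end{prop}

\begin{proof}
We may assume that $R$ is large and $\|g\|_\infty=1$. Fix $z=(x,t)$ and write each word of length $N$ as $v=v_1\cdots v_k$, with $|v_i|=n$. Then
\[
\cL_\Psi^Ng(z)=\sum_ve^{\Psi_N(T_v^{-1}z)}\,g\big(v_1,t+\tau_N(vx)\big).
\]

\emph{Factorizing the weight.} Let $\ell=\lceil\epsilon_1\log R\rceil\le n$, with $\epsilon_1$ small. Let $y_i$ be a fixed right-infinite extension of the first $\ell$ symbols of $v_i$, and let $y_{k+1}=x$. The \emph{label} of $v$ consists of $y_1,\dots,y_k$ and of the numbers $\tau_n(v_iy_{i+1})\in\bT$, rounded to precision $\theta^\ell$. The words with a given label form a product $V_1\times\dots\times V_k$. There are at most $CR^{C\epsilon_1k}$ labels, and we fix $\epsilon_1$ so that this is at most $CR^{cr/2}$.

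The label determines the point $T^{in}T_v^{-1}z$ up to distance $O(\theta^\ell)$, for $1\le i\le k$. By \eqref{e.dist}, on each label
\[
e^{\Psi_N(T_v^{-1}z)}=\big(1+O(n\theta^{\alpha\ell})\big)\prod_{i=1}^kA_i(v_i),\qquad|A_i|\le e^{\epsilon n}Z.
\]

\emph{Factorizing the phase.} Let $a_i$ be the first symbol of $y_i$, and put $v_{k+1}^+=x$. By the definition of $\Delta$,
\[
\tau_N(vx)=\sum_{i=1}^k\big(\tau_n(v_iy^{a_{i+1}})+\Delta(v_i^-,v_{i+1}^+)\big)+O(\theta^n).
\]
By Bernstein's inequality, $g$ is $CR$-Lipschitz in $t$. Dropping the error terms in the weight and in the phase therefore changes $\cL_\Psi^Ng(z)$ by at most
\[
C\big(n\theta^{\alpha\ell}+R^{-1}\big)e^{\epsilon N}\Gamma_n^k.
\]

\emph{The main term.} Expand $g$ in its at most $4R+1$ Fourier modes, whose coefficients are bounded by $1$. Fix a mode $b$, a label, and the words $v_1,v_4,\dots,v_{3r+1}$. The sum over the other words is a product of $r$ sums, over the pairs $(v_{3j-1},v_{3j})$. In each of them, every factor except $e(b\Delta(v_{3j-1}^-,v_{3j}^+))$ depends on one word only, so Proposition \ref{p.fup} applies. The main term is thus at most
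\[
CR\cdot R^{cr/2}\cdot e^{\epsilon N}\Gamma_n^{5r+1}R^{-cr}\le CR^{-1}e^{\epsilon N}\Gamma_n^{5r+1}.
\]
Finally $N\le C\log R$, $\Gamma_n=R^{o(1)}$, and $\theta^{\alpha\ell}$ is at most a fixed negative power of $R$. The proposition follows for small $\epsilon$.
\end{proof}

\subsection{A parametrix}
Fix a smooth function $\varsigma$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\Pi_j$ be the Fourier multiplier $\varsigma(b/2^j)$ in the variable $t$, and let $\Pi'_j=\Pi_j-\Pi_{j-1}$. Let $E_ng$ be obtained from $g$ by replacing $x$ with $v^+$, where $v$ is formed by the first $n$ symbols of $x$. These operators are uniformly bounded on $C^0$ and on $C^\beta$, and
\[
\|g-\Pi_jg\|_\infty\le C2^{-j\beta}\|g\|_\beta,\qquad\|g-E_ng\|_\infty\le\theta^{\beta n}\|g\|_\beta .
\]
Suppose that $g$ has degree at most $R$ in $t$, where $R\ge1$, and that $0<\beta\le\alpha$. Then \eqref{e.dist} and Bernstein's inequality give
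\begin{equation}\label{e.LY}
\|\cL_\Psi^ng\|_\beta\le Cn\,\|\cL_{\re\Psi}^n1\|_\infty\big(R^\beta\|g\|_\infty+\theta^{\beta n}|g|_{\beta,n}\big),
\end{equation}
where $|g|_{\beta,n}$ is the $\beta$-H\"older constant of $g$ in $x$ inside cylinders of length $n$.

Let $n_j$ and $N_j$ be the values of $n$ and $N$ for $R=2^j$. Given $j_0\ge2$ and $n_0\ge1$, define
\[
\cN_\Psi=\cL_\Psi^{n_0}\Pi_{j_0}+\sum_{j>j_0}\cL_\Psi^{N_j}\Pi'_j,\qquad
\cQ_\Psi=\sum_{l<n_0}\cL_\Psi^l\Pi_{j_0}+\sum_{j>j_0}\ \sum_{l<N_j}\cL_\Psi^l\Pi'_j .
\]

\begin{prop}\label{p.param}
For every small $\beta\in(0,\alpha)$ there is $\epsilon>0$ such that the following hold uniformly on $\cU$, with operator norms taken on $C^\beta$.
\begin{enumerate}
\item[(a)] $\sum_{j>j_0}\|\cL_\Psi^{N_j}\Pi'_j\|\to0$ as $j_0\to\infty$.
\item[(b)] For fixed $j_0$, $\|\cL_\Psi^{n_0}\Pi_{j_0}(I-E_{n_0})\|\to0$ as $n_0\to\infty$.
\item[(c)] The operators $\cN_\Psi:C^\beta\to C^\beta$ and $\cQ_\Psi:C^\beta\to C^0$ are holomorphic in $\Psi$, and $(I-\cL_\Psi)\cQ_\Psi=I-\cN_\Psi$.
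\end{enumerate}
\end{prop}

\begin{proof}
Let $\|g\|_\beta\le1$ and $h=\cL_\Psi^{N_j}\Pi'_jE_{n_j}g$. Proposition \ref{p.high} gives $\|h\|_\infty\le C2^{-c_1j}$. For small $\epsilon$, \eqref{e.LY} with exponent $\alpha$ gives $\|h\|_\alpha\le C2^{2j}$. By interpolation, $\|h\|_\beta\le C2^{-c_1j/2}$ whenever $\beta$ is small.

Fix such a $\beta$. Decrease $\epsilon$ so that $e^\epsilon\theta^\beta<1$ and $N_je^{\epsilon N_j}\Gamma_{N_j}\le C2^{j\beta/2}$. Since $\theta^{n_j}\le2^{-2j}$, \eqref{e.LY} gives
\[
\|\cL_\Psi^{N_j}\Pi'_j(g-E_{n_j}g)\|_\beta\le C2^{j\beta/2}\big(2^{j\beta}\theta^{\beta n_j}+\theta^{\beta N_j}\big)\le C2^{-j\beta/2}.
\]
This proves (a). Similarly, the norm in (b) is at most $Cn_0e^{\epsilon n_0}\Gamma_{n_0}2^{j_0\beta}\theta^{\beta n_0}$. The $j$-th term of $\cQ_\Psi g$ is $O(2^{-j\beta/2})$ in $C^0$. So both series converge uniformly on $\cU$, and the identity in (c) follows by telescoping.
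\end{proof}

\subsection{The leading eigenvalue}
Fix $\beta$ and $\epsilon$ as above, and write $\cL=\cL_\Phi$. In this subsection $\varrho$ may be either $1$ or $\tau$. For $\re\zeta>0$ put
\[
\cR_\varrho(\zeta)=\sum_{n\ge0}\cL_{\Phi-\zeta\varrho}^n .
\]

\begin{prop}\label{p.gap}
There are $\gamma>0$, a function $\psi>0$ lying in $C^{\alpha'}$ for all $\alpha'<\alpha$, and a positive measure $\sm$, such that $\cL\psi=\psi$, $\cL^*\sm=\sm$, $\sm(\psi)=1$, and the following hold.
\begin{enumerate}
\item[(a)] $\nu=\psi\sm$ is the unique equilibrium state of $\Phi$, and it has full support.
\item[(b)] $\|\cL^ng-\sm(g)\psi\|_\infty\le Ce^{-\gamma n}\|g\|_\beta$.
\item[(c)] As an operator from $C^\beta$ to $C^0$, $\cR_\varrho$ extends meromorphically to a neighborhood of $\{-\gamma\le\re\zeta\le1,\ |\im\zeta|\le\pi\}$. Its only pole there is a simple pole at $0$, with residue $g\mapsto\sm(g)\psi/\nu(\varrho)$.
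\end{enumerate}
\end{prop}

\begin{proof}
\emph{Continuation.} Consider the rectangle $-\epsilon/(2\max\varrho)<\re\zeta<2$, $|\im\zeta|<4$. For large $H$, the potential $\Psi=\Phi-\zeta\varrho$ stays in $\cU$. The operator $\Pi_{j_0}E_{n_0}$ has finite rank. Choosing $j_0$ and then $n_0$ large, we see that $\cN_\Psi$ is a finite rank operator plus an operator of norm at most $\frac12$. At $\zeta=1$, \eqref{e.LY} shows that $\|\cN_\Psi\|<1$ if $n_0$ is large. By the analytic Fredholm theorem, $(I-\cN_\Psi)^{-1}$ is meromorphic on the rectangle. Hence $\cQ_\Psi(I-\cN_\Psi)^{-1}$ is a meromorphic continuation of $\cR_\varrho$. It is a right inverse of $I-\cL_\Psi$, so at any pole its leading Laurent coefficient takes values in the continuous fixed points of $\cL_\Psi$.

\emph{The eigenfunction.} By \eqref{e.blowup}, $\cR_1(\zeta)1$ has a pole at $0$. Its leading coefficient $\psi$ is nonnegative and nonzero, and $\cL\psi=\psi$. The zero set of $\psi$ contains its own preimage, so $\psi>0$ by Lemma \ref{l.minimal}(b). Thus $h\mapsto\cL(\psi h)/\psi$ is a Markov operator with positive transition probabilities. Let $\nu$ be a stationary probability for it, and put $\sm=\nu/\psi$. The measure $\nu$ is $T$-invariant, and it has full support by Lemma \ref{l.minimal}(b). The powers of $\cL$ are bounded on $C^0$, so $\|\cR_\varrho(\zeta)\|\le C/\re\zeta$ for $0<\re\zeta\le1$. In particular, poles on the imaginary axis are simple.

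\emph{Poles on the imaginary axis.} Let $\psi G\ne0$ be a continuous fixed point of $\cL_{\Phi-i\vartheta\varrho}$, with $|\vartheta|\le\pi$. Then $G(z)$ is a convex combination, with positive coefficients, of the values of $e^{-i\vartheta\varrho}G$ on $T^{-1}z$. By Lemma \ref{l.minimal}(b), $|G|$ is maximal everywhere, and hence $G\circ T=e^{-i\vartheta\varrho}G$. The Fourier coefficients of $G$ in $t$ therefore satisfy
\[
G_b\circ\sigma=e\big(b\tau-\vartheta\varrho/2\pi\big)G_b .
\]
For either choice of $\varrho$, Lemma \ref{l.minimal}(a) forces $\vartheta=0$ and $G$ constant. So $0$ is the only pole on this segment, and the residue there takes values in the multiples of $\psi$. Applying $\sm$ to $(I-\cL_{\Phi-\zeta\varrho})\cR_\varrho(\zeta)g=g$ gives
\[
\sm\big((1-e^{-\zeta\varrho})\cR_\varrho(\zeta)g\big)=\sm(g),
\]
which identifies the residue. Poles are isolated, so (c) holds for small $\gamma$.

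\emph{Conclusion.} Part (b) is Cauchy's formula for the power series $\cR_1(\zeta)=\sum e^{-\zeta n}\cL^n$. By (b) the stationary measure is unique, and Lemma \ref{l.jensen} gives (a). Finally, $\cL^{n+1}1-\cL^n1$ is exponentially small in $C^0$ by (b), and is $e^{o(n)}$ in $C^\alpha$ by \eqref{e.LY}. By interpolation, $\psi\in C^{\alpha'}$ for all $\alpha'<\alpha$.
\end{proof}

\begin{prop}\label{p.analytic}
The pressure of $T$ is real analytic near $\Phi$ in $C^\alpha(\Omega)$.
\end{prop}

\begin{proof}
Let $\cP g=\sm(g)\psi$, a projection of rank one on $C^\beta$. Fix $j_0$ and $\alpha'\in(\beta,\alpha)$. Uniformly for $\|g\|_\beta\le1$, the function $(\cL^{n_0}-\cP)\Pi_{j_0}E_{n_0}g$ is $O(e^{-\gamma n_0})$ in $C^0$ by Proposition \ref{p.gap}(b), and $e^{o(n_0)}$ in $C^{\alpha'}$ by \eqref{e.LY}. So it tends to $0$ in $C^\beta$ as $n_0\to\infty$. Also
\[
\|\cP(I-\Pi_{j_0}E_{n_0})\|\le C\big(2^{-j_0\beta}+\theta^{\beta n_0}\big).
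\]
Together with Proposition \ref{p.param}, this lets us choose $j_0$, then $n_0$, and then a complex neighborhood $\mathcal V$ of $\Phi$, so that $\cN_{\Psi-\zeta}$ is as close as we wish to $e^{-\zeta n_0}\cP$ for all $\Psi\in\mathcal V$ and $|\zeta|\le1/n_0$.

The spectrum of $\cN_{\Psi-\zeta}$ then consists of a part near $0$ and a simple eigenvalue close to $e^{-\zeta n_0}$, which is holomorphic in $(\Psi,\zeta)$. By Rouch\'e's theorem, this eigenvalue equals $1$ at a single point $\zeta(\Psi)$ of the disc, and $\zeta(\Psi)$ is holomorphic in $\Psi$.

Let $\Psi$ be real and close to $\Phi$, so that $|P(\Psi)|<1/n_0$. If $I-\cN_{\Psi-P(\Psi)}$ were invertible, then by Proposition \ref{p.param}(c) the sum in \eqref{e.blowup} would stay bounded as $\zeta\downarrow P(\Psi)$. This is impossible, so $P(\Psi)=\zeta(\Psi)$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s.A}

Define $\Phi$ by \eqref{e.Phi}. By Lemma \ref{l.reduction} and Proposition \ref{p.gap}(a), the measure $\mu$ corresponding to $\nu=\psi\sm$ is the unique equilibrium state of $\phi$, and it has full support.

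For $\phi'$ near $\phi$, the number $P(f,\phi')$ is the zero of $p\mapsto P(\phi'^\sharp-p\varrho)$. This function has slope at most $-\min\varrho$. Proposition \ref{p.analytic} and the implicit function theorem give analyticity.

It remains to prove exponential mixing. Let $g_1,g_2$ be H\"older, and take $\beta$ smaller than their exponents. Consider first case (I). For compactly supported functions $G_1,G_2$ on $\hat\Sigma\times\bR$, put
\[
c_n=\sum_{k\in\bZ}\tilde\nu\big(G_1\cdot G_2\circ S^kF^n\big).
\]
For $G_i=\chi\cdot g_i\circ\pi$ we have $c_n=\nu(\tau)\int g_1\cdot g_2\circ f^n\,d\mu$ and $\tilde\nu(G_i)=\nu(\tau)\mu(g_i)$. So we must show that $c_n$ converges exponentially fast to $c_\infty=\tilde\nu(G_1)\tilde\nu(G_2)/\nu(\tau)$.

Suppose first that $G_1,G_2$ do not depend on the past and are supported in $|s|\le l$. Let $c_n^+$ be the part of $c_n$ with $k\ge0$. It equals $c_n$ for $n>2l$ and vanishes for $n<-2l$. Put $G^\zeta(x,t)=\sum_{s\equiv t}e^{\zeta s}G(x,s)$. For $\re\zeta>0$,
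\[
\sum_{n\in\bZ}e^{-\zeta n}c_n^+=\sum_{k\ge0}\nu\big(G_1^\zeta\,e^{-\zeta\tau_k}\,G_2^{-\zeta}\circ T^k\big)=\sm\big(G_2^{-\zeta}\,\cR_\tau(\zeta)(\psi G_1^\zeta)\big).
\]
This function is $2\pi i$-periodic. Multiply it by $e^{\zeta n}$, integrate over $[1-i\pi,1+i\pi]$, and move the segment to $\re\zeta=-\gamma$. The horizontal sides cancel, and Proposition \ref{p.gap}(c) gives
\begin{equation}\label{e.corr}
|c_n-c_\infty|\le Ce^{Cl-\gamma n}\|G_1\|_\beta\|G_2\|_\beta\qquad(n>2l).
\end{equation}

In general, replace the coordinates of index less than $-l$ by reference values in the arguments of $G_1$ and $G_2$. This changes $c_n$ and $c_\infty$ by $O(\theta^{\beta l})$, since boundedly many $k$ contribute at each point. Then compose both functions with $S^l$, which changes neither quantity. The new functions do not depend on the past, are supported in $|s|\le Cl$, and have norms at most $Ce^{Cl}$. Applying \eqref{e.corr} with $l$ a small multiple of $n$ proves the claim.

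In case (II), functions that do not depend on the past satisfy $\nu(G_1\cdot G_2\circ T^n)=\sm(G_2\,\cL^n(\psi G_1))$. Proposition \ref{p.gap}(b) and the same approximation complete the proof.\qed

\section{Proof of Theorem \ref{B}}\label{s.B}

\subsection{A polynomial bound}
The next lemma applies to every potential, frozen or not.

\begin{lemma}\label{l.poly}
If $\Phi\in C^\alpha(\Omega)$ is real and $P(\Phi)=0$, then $\sum_{|v|=n}Z(v)\le Cn^C$ for $n\ge1$. Consequently, every random nonempty word $W$ of finite mean length, with Shannon entropy $H(W)$, satisfies
\begin{equation}\label{e.gibbs}
H(W)+\bE\log Z(W)\le C\log\big(2\bE|W|\big).
\end{equation}
\end{lemma}

\begin{proof}
The constant potential $-h_{\rm top}(\sigma)$ is not frozen. Its equilibrium state is the product of the Parry and Lebesgue measures, which gives mass at least $r^C$ to every ball of radius $r\le\frac12$. Apply Proposition \ref{p.gap}(b), for this potential, to a bump function on such a ball. We find $l\le C\log(1/r)$ such that $T^l$ maps every ball of radius $r$ onto $\Omega$.

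Take $r=\frac12n^{-1/\alpha}$ and any $z\in\Omega$. For each word $v$ of length $n$, let $z_v$ realize $Z(v)$, and choose $z'_v\in T^{-l}z$ within distance $r$ of $T^nz_v$. The points $T_v^{-1}z'_v$ are distinct preimages of $z$ under $T^{n+l}$. By \eqref{e.dist},
\[
\cL_\Phi^{n+l}1(z)\ge C^{-1}e^{-Cl}\sum_{|v|=n}Z(v).
\]
By \eqref{e.Z} we must have $\min\cL_\Phi^{n+l}1\le1$, which gives the first claim. Hence $\sum_v|v|^{-C'}Z(v)<\infty$ for some $C'$, the sum running over nonempty words. Inequality \eqref{e.gibbs} follows from Jensen's inequality.
\end{proof}

\subsection{Permuting loops}
Let $\phi$ be as in Theorem \ref{B}. We may assume that $\Phi\in C^\alpha(\Omega)$ and that the functions $\Phi(x,\cdot)$ are bounded in $C^{1+\alpha}$, with $\alpha<1$. An ergodic equilibrium state of zero entropy lifts to an ergodic $\nu\in\cM_T$ with $h_\nu(T)=0$ and $\nu(\Phi)=0$. It suffices to prove that $\nu$ is carried by a periodic orbit.

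Fix $l_0$ with $\theta^{l_0}\le\frac12$, and write $\delta=2^{-k}$. Partition $\Omega$ into cells, each the product of a cylinder of length $l_0k$ and a dyadic arc of length $\delta$. For $\nu$-almost every point $(x,t)$, the cells $Y_k$ that contain it satisfy, for all large $k$,
\begin{equation}\label{e.cells}
\nu(Y_k)\ge\delta^{1+\alpha/10},\qquad\nu(Y_{k+1})\ge k^{-2}\nu(Y_k).
\end{equation}
Indeed, the cells whose mass is less than $k^{-2}\delta$ times the mass of their cylinder have total mass at most $k^{-2}$. The cells that violate the second inequality have total mass $O(k^{-2})$. So \eqref{e.cells} follows from the Borel--Cantelli lemma and the Shannon--McMillan--Breiman theorem. Fix such a point.

For $z\in Y_k$, let $R$ be the first return time to $Y_k$. The word $w$ formed by the first $R$ symbols of $z$ is its \emph{loop}. We give $Y_k$ the conditional measure $\nu(\cdot\,|Y_k)$.

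\begin{lemma}\label{l.commute}
For large $k$, two independent loops fail to commute with probability $p_k\le Ck\delta^{\alpha/10}$.
\end{lemma}

\begin{proof}
By Kac's formula, $\bE R\le\delta^{-1-\alpha/10}$ and $\bE\,\Phi_R(z)=0$. Write $z+s$ for the rotation of $z$ by $s$, and put $G=(\partial_t\Phi)_R(z)$. As $T$ commutes with rotations,
\begin{equation}\label{e.taylor}
|\Phi_R(z+s)-\Phi_R(z)-sG|\le CR|s|^{1+\alpha}.
\end{equation}
Take $s=\pm\delta^{1/2}$ with the sign of $G$. Since $\log Z(w)\ge\Phi_R(z+s)$, \eqref{e.gibbs} gives $\delta^{1/2}\bE|G|\le C\delta^{(1+\alpha)/2}\bE R+Ck$. Therefore, for large $k$,
\[
\bE|G|\le\delta^{-1+\alpha/3}.
\]

Let $N=2\lceil\delta^{-\alpha/10}\rceil$. Take independent points $z_i=(x_i,t_i)\in Y_k$, for $1\le i\le N$, with data $R_i,w_i,G_i$. The word $W=w_1\cdots w_N$ is admissible. Starting from any $z'_{N+1}\in Y_k$, define $z'_i=(x'_i,t'_i)=T_{w_i}^{-1}z'_{i+1}$. By descending induction, $x'_i$ agrees with $x_i$ in its first $R_i+l_0k$ symbols, and $|t'_i-t_i|\le C(N+1-i)\delta$. The orbits of $z'_i$ and $(x_i,t'_i)$ are at distance $O(\theta^{R_i-j}\delta)$ at time $j\le R_i$. Hence their Birkhoff sums of length $R_i$ differ by $O(\delta^\alpha)$. With \eqref{e.taylor}, we obtain
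\[
\log Z(W)\ge\sum_{i=1}^N\Big(\Phi_{R_i}(z_i)-CN\delta|G_i|-CR_i(N\delta)^{1+\alpha}-C\delta^\alpha\Big).
\]
The expectation of the right side is at least $-CN^3\delta^{\alpha/3}\ge-C$. So \eqref{e.gibbs} gives $H(W)\le Ck$.

Now condition on the unordered pairs $\{w_{2i-1},w_{2i}\}$. Their orders are independent and uniform, and each pair that does not commute contributes one bit to $W$. Thus $H(W)\ge\frac N2p_k\log2$, and the lemma follows.
\end{proof}

Two words commute exactly when they are powers of the same primitive word. So there is a primitive word $u_k$ such that a loop of $Y_k$ is a power of $u_k$ with probability at least $1-p_k$. Let $B_k\subset Y_k$ be the set of points whose first $k^3$ successive loops are all powers of $u_k$. The first return map preserves the conditional measure, so \eqref{e.cells} gives
\[
\nu(Y_k\setminus B_k)\le k^3p_k\,\nu(Y_k)\le k^5p_k\,\nu(Y_{k+1}).
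\]
By Kac's formula for the first return map to $Y_k$, a point of $Y_{k+1}$ makes on average at most $k^2$ loops of $Y_k$ before it returns to $Y_{k+1}$. With probability tending to $1$, therefore, a loop of $Y_{k+1}$ is a power of both $u_k$ and $u_{k+1}$. Hence $u_k$ is eventually equal to a fixed word $u$. For large $k$, the set $B_k$ is nonempty and $k^3\ge l_0k$, so the cylinder of $Y_k$ contains $u^\infty$. We conclude that $x=u^\infty$.

By ergodicity, $\bar\nu$ is carried by one periodic orbit of $\sigma$. The return map of $T$ to a circle over this orbit is a rotation. If it were irrational, $\nu$ would equal $\bar\nu\times{\rm Leb}$. Then $\bar\nu$ would be an equilibrium state for $\sigma$ and the H\"older potential $\int\Phi(\cdot,t)\,dt$. That equilibrium state has full support \cite{Bow75}, a contradiction. So the rotation is rational and $\nu$ is periodic.\qed

\section{Proof of Theorem \ref{C} and of the Main Theorem}\label{s.C}

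\subsection{Homoclinic excursions}
Write $M=\Lambda\backslash\mathbb H$, where $\mathbb H=\bR^2\times\bR$ has the product
\[
(a,t)(a',t')=\big(a+a',\,t+t'+\tfrac12\omega(a,a')\big).
\]
The lattice $\Lambda$ projects onto $\bZ^2$ and meets the center in $\bZ$, and the area form $\omega$ is integer valued on $\bZ^2$. Give $M$ a left-invariant metric, so that the central translations $X_t$ are isometries.

The automorphism $f$ induces a hyperbolic matrix $A$, with spectral radius $\lambda_A>1$. A frozen potential $\phi$ for $f$ gives the frozen potential $\phi+\phi\circ f$ for $f^2$, so we may assume $\det A=1$. In suitable exponential coordinates, $f(a,t)=(Aa,t)$. It preserves the contact form $dt-\frac12\omega(a,da)$ and is of type (II).

Write $v=v^s+v^u$ for the stable and unstable components of a vector, and put $Q(v)=\frac12\omega(v^u,v^s)$. For $\gamma=(v,c)\in\Lambda$ and $z=\Lambda(a,t)$, the group law gives
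\[
z\cdot(-v^u,0)=X_{\vartheta_\gamma(a)}\big(z\cdot(v^s,0)\big),\qquad\vartheta_\gamma(a)=c-\omega(a,v)+Q(v)\in\bT.
\]
To \emph{insert $\gamma$ at time $n$} in the orbit of $z$ means to replace $z$ by $z'=f^{-n}(f^nz\cdot(-v^u,0))$. Let $\vartheta=\vartheta_\gamma(a)$, where $a$ is the projection of $f^nz$ to $\bT^2$. Then
\begin{equation}\label{e.insert}
\begin{aligned}
d(f^jz',f^jz)&\le C|v|\lambda_A^{j-n}&&(j\le n),\\
d(f^jz',X_\vartheta f^jz)&\le C|v|\lambda_A^{n-j}&&(j\ge n).
\end{aligned}
\end{equation}
In $\bT^2$, the two orbits differ by $A^{j-n}v^u$ at time $j$. For $v\in\bZ^2\setminus\{0\}$ we have $|v^u|\ge(C|v|)^{-1}$. So they are at distance at least $2\epsilon_0$ at some time $j$ with $|j-n|\le C\log(2|v|)$, where $\epsilon_0>0$ depends only on $A$.

The integer matrix $J=A-A^{-1}$ satisfies $Q(Jv)=-dQ(v)$, where $d=(\operatorname{tr}A)^2-4$ is a positive integer. Fix $\gamma_1=(v,c_1)$ and $\gamma_2=(Jv,c_2)$ in $\Lambda$, with $v\ne0$.

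\begin{lemma}\label{l.gadget}
For $a\in\bT^2$ and small $\delta>0$, there is an integer $1\le k\le\delta^{-C}$ with the following property. Consider the list of $2d+2$ elements formed by $d$ copies each of $\gamma_1^k$ and $\gamma_1^{-k}$, together with $\gamma_2^k$ and $\gamma_2^{-k}$. Their angles at $a$ are $O(\delta)$ modulo $1$, and they add up to $0$.
\end{lemma}

\begin{proof}
Put $L_1=c_1-\omega(a,v)$ and $L_2=c_2-\omega(a,Jv)$. The angles are
\[
\pm kL_1+k^2Q(v)\qquad\text{and}\qquad\pm kL_2-dk^2Q(v),
\]
so their sum over the list is $0$ for every $k$.

Heilbronn's theorem \cite{Hei} implies that, for every real $\xi$ and every $N\ge1$, some $1\le k_2\le N$ has $k_2^2\xi$ within $CN^{-1/3}$ of an integer. Take $N=\lceil\delta^{-3}\rceil$. Dirichlet's theorem gives $1\le k_1\le C(N/\delta)^2$ with $k_1L_1$ and $k_1L_2$ within $\delta/N$ of integers. Apply Heilbronn's theorem to $\xi=k_1^2Q(v)$, and let $k=k_1k_2$.
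\end{proof}

\subsection{Proof of Theorem \ref{C}}
Suppose that $\phi\in C^\alpha(M)$ is frozen. After subtracting a constant, there is an ergodic $\mu$ with $h_\mu(f)=0$ and $\mu(\phi)=P(f,\phi)=0$. Use a Markov partition of diameter less than $\epsilon_0$. By Lemma \ref{l.poly}, there is $C_3$ such that, for $n\ge2$,
\begin{equation}\label{e.polyM}
\sum_{z\in E}e^{\phi_n(z)}\le n^{C_3}
\end{equation}
whenever the points of $E$ are $(n,\epsilon_0)$-separated after projection to $\bT^2$.

Fix a small $\epsilon>0$ and a large integer $K$. Let $m\to\infty$, and put
\[
n=\lfloor e^{\alpha m/4}\rfloor,\qquad\delta=e^{-2\epsilon m/\alpha}.
\]
The constants $C$ below do not depend on $\epsilon$, $K$ or $m$.

\emph{Choice of an orbit.} By \eqref{e.polyM}, the function $C_3\log n-\phi_n$ is nonnegative, and its mean is $C_3\log n$. So $\phi_n\ge-C_3\log n$ on a set of measure at least $\frac12$. Since the entropy is zero, the Shannon--McMillan--Breiman theorem gives at most $e^{\epsilon m}$ subsets of $\bT^2$, of diameter at most $e^{-m}$, whose union has projected measure at least $0.99$. We can therefore choose $z$ with $\phi_n(z)\ge-C_3\log n$ whose projected orbit lies in this union for at least $90\%$ of the times in $[0,n)$.

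Cut $[0,n)$ into windows of length $\lfloor e^{2\epsilon m}\rfloor$. In at least $n^{1/2}$ windows, the orbit lies in the union at least half of the time. In each of these, by the pigeonhole principle, it visits one of the small sets at $2d+2$ times that are $m^2$ apart from each other and from the ends of the window. Choose a point $a$ of that set. Assign to these times the elements given by Lemma \ref{l.gadget} for $a$ and $\delta$. Their projections to $\bZ^2$ have norm at most $e^{C\epsilon m}$.

\emph{Many orbits of large weight.} Select any $K$ of these windows. Insert their elements from left to right, and call the resulting point $z'$. By \eqref{e.insert}, each insertion takes place within $2e^{-m}$ of the corresponding point $a$. So its angle differs from the value at $a$ by at most $2e^{C\epsilon m-m}$. The accumulated angle is therefore $O(\delta)$ inside a selected window, and at most $Ke^{-m/2}$ elsewhere. By \eqref{e.insert} and the H\"older property,
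\[
|\phi_n(z')-\phi_n(z)|\le CK\epsilon m+CKe^{2\epsilon m}\delta^\alpha+Cn\big(Ke^{-m/2}\big)^\alpha\le CK\epsilon m
\]
for large $m$. If $\epsilon$ was chosen small, this is at most $\frac K4\log n$.

Two different selections give points that are $(n,\epsilon_0)$-separated in $\bT^2$. Indeed, consider a window that belongs to only one of them. There, one orbit moves $2\epsilon_0-o(1)$ away from the orbit of $z$, while the other stays within $o(1)$ of it. Now \eqref{e.polyM} yields
\[
\binom{\lfloor n^{1/2}\rfloor}{K}\,n^{-C_3-K/4}\le n^{C_3}.
\]
This fails for $K>8C_3$ and large $m$.\qed

\subsection{Proof of the Main Theorem}
In case (a), a frozen $\phi\in C^{1+\alpha}(M)$ would have an ergodic equilibrium state of zero entropy, and Theorem \ref{B} would give a periodic point. In case (b), no H\"older potential is frozen, by Theorem \ref{C}. So all equilibrium states have positive entropy. Theorem \ref{A} gives the other conclusions, except in case (b) with $\det A=-1$.

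In that case, apply Theorem \ref{A} to $f^2$ and $\phi+\phi\circ f$. The pressure of this pair is $2P(f,\phi)$. Its equilibrium state is $f$-invariant by uniqueness, and every equilibrium state of $(f,\phi)$ coincides with it. Exponential mixing passes from $f^2$ to $f$.\qed

\end{document}
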